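\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\numberwithin{equation}{section}

\title{On uniqueness of spherically symmetric planets for given normal mode spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the inverse problem of free oscillations: do the eigenfrequencies of a spherically symmetric, self-gravitating elastic planet determine its density, bulk modulus and rigidity? For a solid planet of given radius and mass, we prove that they do, with any finite number of discontinuities and no condition on the wave speeds. We then prove uniqueness for planets with a fluid outer core, under Herglotz conditions in the core and in the mantle. Both results are global and use only a M\"untz set of angular orders. The proof continues the spectral determinants from the order $\ell$ to the order $-\ell-1$. This supplies the norming constants in a Kneser--Sommerfeld expansion and, at $\ell=0$, splits the spheroidal system into scalar equations.
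\end{abstract}

\section{Introduction}

Free oscillations are one of the main sources of information on the interior of a planet. In the standard model \cite{AJP,DT}, the planet is a non-rotating, self-gravitating, isotropic elastic ball of radius $a$ in hydrostatic equilibrium. Its density $\rho$, bulk modulus $\kappa$ and rigidity $\mu$ depend only on the distance $r$ to the centre. Separation of variables splits the oscillations of angular order $\ell$ into two families. If $\lambda$ is the square of the frequency, the \emph{toroidal} modes solve
\begin{equation}\label{SL}
-(\mu r^4w')'+(\ell-1)(\ell+2)\,\mu r^2w=\lambda\rho r^4w .
\end{equation}
The \emph{spheroidal} modes solve a system of order six, recalled in Section~\ref{sec:strategy}, which couples compression, shear and the gravitational potential. For $\ell\ge2$ we denote by $\Sigma^T_\ell$ and $\Sigma^S_\ell$ the nonzero eigenvalues of these two problems, counted with multiplicity.

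Backus and Gilbert \cite{BG} studied the recovery of $(\rho,\kappa,\mu)$ from such frequencies and the mass, and showed that finitely many data leave an infinite-dimensional family of models. Whether the complete data determine the model has, to our knowledge, remained open. There are two obstacles. A single spectrum does not determine a Sturm--Liouville operator: one also needs norming constants or a second boundary condition \cite{Borg}, and the frequencies directly provide neither. Moreover, $\kappa$ appears only in the spheroidal system, whose eigenvalues give one scalar determinant rather than a matrix Weyl function.

Several partial results are known. Hald \cite{Hald80,Hald84} recovered the upper mantle from toroidal spectra when the lower mantle is given. Brodskii and Levshin \cite{BL} obtained wave speeds from the asymptotics of the frequencies. De~Hoop, Ilmavirta and Katsnelson \cite{HIK1,HIK2} proved spectral rigidity, that is, the absence of isospectral deformations, for the wave speed in scalar models. They allow discontinuities, and assume a Herglotz condition and further conditions on the periodic rays.

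Our starting point is the work of Gobin, Gr\'ebert, Helffer and Nicoleau \cite{GGHN} on radial Schr\"odinger operators, in which spectra with distinct angular momenta take the place of norming constants. They treat a M\"untz set of angular momenta by Regge interpolation. For certain pairs of angular momenta, they use the Kneser--Sommerfeld formula to reduce local uniqueness to an ordinary differential equation; see also \cite{GGHN2} for AKNS operators. We carry this scheme over to the elastic-gravitational system.

We fix the gravitational constant $G\ge0$. A \emph{model} is a triple of functions $\rho>0$, $\kappa>0$, $\mu\ge0$ on $[0,a]$ that are $C^\infty$ on each of finitely many closed layers, and are smooth even functions of $r$ near $0$. The inequalities hold up to the boundary of each layer, and values at the interfaces are ignored when models are compared. A model is \emph{solid} if $\mu>0$ on every closed layer. Throughout, $\mathcal L$ is a set of integers $\ell\ge2$ such that
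\begin{equation}\label{muntz}
\sum_{\ell\in\mathcal L}\frac1\ell=+\infty ,
\end{equation}
and a tilde marks the quantities attached to a second model.

\begin{thm}[Solid planets]\label{thm:solid}
Consider two solid models with the same radius and the same mass. If $\Sigma^T_\ell=\tilde\Sigma^T_\ell$ for all $\ell\in\mathcal L$, then $\rho=\tilde\rho$ and $\mu=\tilde\mu$. If moreover $\Sigma^S_\ell=\tilde\Sigma^S_\ell$ for all $\ell\in\mathcal L$, then $\kappa=\tilde\kappa$.
\end{thm}

The number and the positions of the interfaces are not assumed known, and arbitrary low-velocity zones are allowed. For $G=0$, the theorem concerns the Lam\'e system in a ball with a traction-free boundary. It also gives rigidity for the unlabelled spectrum, since a continuous function with values in a countable set is constant.

\begin{coro}[Spectral rigidity]
Consider a family of solid models of fixed radius and mass, indexed by an interval, along which each eigenvalue of each type and order varies continuously. If the set of all eigenvalues is constant, then so is the family.
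\end{coro}

By the min--max principle, the continuity assumption holds, for instance, when the coefficients vary continuously in $L^\infty$.

We now turn to planets with the structure of the Earth. The wave speeds are $v_P=((\kappa+\frac43\mu)/\rho)^{1/2}$ and $v_S=(\mu/\rho)^{1/2}$. A model is \emph{terrestrial} if it has a solid inner core $(0,a_1)$, a fluid outer core $(a_1,a_2)$ where $\mu=0$, and a solid mantle $(a_2,a)$, and if the following conditions hold.
\begin{itemize}
\item[(H1)] In the mantle, $r/v_S$ and $r/v_P$ are strictly increasing, and $\rho$ is continuous wherever $v_S$ is.
\item[(H2)] In the core $(0,a_2)$, the function $r/v_P$ is strictly increasing and is discontinuous exactly at $a_1$. Its supremum there is less than $a/v_P(a)$.
\end{itemize}
These are Herglotz conditions, imposed separately on the mantle and on the core. They allow the drop of $v_P$ at the top of the core, and they reflect the structure of reference models such as the isotropic, ocean-free version of \cite{PREM}. No assumption is made on the stratification of the fluid.

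\begin{thm}[Terrestrial planets]\label{thm:earth}
Let $G>0$. Two terrestrial models with the same radius, such that $\Sigma^T_\ell=\tilde\Sigma^T_\ell$ and $\Sigma^S_\ell=\tilde\Sigma^S_\ell$ for all $\ell\in\mathcal L$, are equal.
\end{thm}

\begin{rem}
The radius must be prescribed, because the model $(\rho,c^2\kappa,c^2\mu)(r/c)$ has the same frequencies for all $c>0$. When $G=0$ the mass must be prescribed too, because the three coefficients can be multiplied by a common constant. In Theorem~\ref{thm:earth}, $\Sigma_\ell^T$ contains the toroidal modes of both the mantle and the inner core, but the two families need not be distinguished.
\end{rem}

Interpolation in the angular momentum goes back to Regge \cite{Regge}, and was used for scalar inverse problems in \cite{Loeffel,Ramm,DN,GGHN}. The Wronskian relation between the orders $\ell$ and $-\ell-1$ is also classical in that theory. The new point here is that interpolation remains possible for the spheroidal system, and leads to two orders, $0$ and $-1$, at which this system is triangular.

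\section{Strategy of the Proof}\label{sec:strategy}

\subsection{The equations}

We use the equations of \cite[Chapter~8]{DT}, with unnormalized vector spherical harmonics. Put
\[
L=\ell(\ell+1),\quad \gamma=\kappa+\tfrac43\mu,\quad \theta=1-\frac{2\mu}\gamma,\quad
\eta=\frac{3\kappa\mu}{\gamma},\quad g(r)=\frac{4\pi G}{r^2}\int_0^r\rho(t)\,t^2dt .
\]
Let $Y$ be a spherical harmonic of degree $\ell$, and $\nabla_1$ the gradient on the unit sphere. A toroidal displacement $W\,\hat r\times\nabla_1Y$, with traction $T$, satisfies
\begin{equation}\label{tor}
W'=\frac Wr+\frac T\mu,\qquad T'=-\frac{3T}r+\Big(\frac{(L-2)\mu}{r^2}-\lambda\rho\Big)W
\end{equation}
in each solid region. The functions $W,T$ are continuous there, and $T=0$ on the boundary of the region. This is \eqref{SL} with $w=W/r$.

A spheroidal displacement $UY\hat r+V\nabla_1Y$ has tractions $R,S$ and changes the gravitational potential by $PY$. With $F=(2U-LV)/r$, it satisfies
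\begin{equation}\label{sph}
\begin{aligned}
U'&=\frac R\gamma-\theta F,\qquad V'=\frac S\mu+\frac{V-U}r,\qquad P'=Q-4\pi G\rho U,\\
R'&=-\frac{4\mu R}{\gamma r}+\frac{2\eta F+LS}r-\rho g\Big(\frac{2U}r+F\Big)+\rho Q-\lambda\rho U,\\
S'&=-\frac{3S+\theta R+\eta F}r+\frac{(L-2)\mu V}{r^2}+\frac{\rho(gU+P)}r-\lambda\rho V,\\
Q'&=-\frac{2Q}r+\frac{LP}{r^2}+\frac{4\pi G\rho LV}r .
\end{aligned}
\end{equation}
In the fluid, $S=0$, the equation for $V'$ is dropped, and the equation for $S'$ becomes
\begin{equation}\label{fluid}
R=\rho(gU+P-\lambda rV).
\end{equation}
For $\lambda\ne0$ this leaves a system for $(U,P,R,Q)$. The functions $U,P,R,S,Q$ are continuous on $(0,a]$, and $V$ is continuous in each solid region. At the surface,
\begin{equation}\label{bc}
R(a)=S(a)=0,\qquad Q(a)+\frac{\ell+1}aP(a)=0 .
\end{equation}
For integers $\ell\ge2$, with finite energy at the centre, both problems are self-adjoint in $L^2(\rho\,dx)$. Taking $L=0$ and $Q=0$ in \eqref{sph} gives the \emph{radial equation}
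\begin{equation}\label{rad}
\begin{aligned}
U'&=\frac1\gamma\Big(R+\frac{4\mu U}r\Big)-\frac{2U}r,\\
R'&=-\frac{4\mu}{\gamma r}\Big(R+\frac{4\mu U}r\Big)+\Big(\frac{12\mu}{r^2}-\frac{4\rho g}r-\lambda\rho\Big)U .
\end{aligned}
\end{equation}

\subsection{The spectral determinants}

We now let $\ell$ vary in the connected set $\mathcal D=\C\setminus(\frac12+\Z)$. For a solid model we put $a_1=a$, so that $(0,a_1)$ is always the central solid region. We write
\[
y=(U,\ V,\ P/r,\ rR,\ rS,\ Q).
\]
A function is \emph{of class $r^\alpha$} if, as $r\to0$, it has an asymptotic expansion in the powers $r^{\alpha+2j}$, $j\ge0$, with coefficients polynomial in $\log r$.

\begin{lemma}\label{lem:frob}
Let $\ell\in\mathcal D$ and $\lambda\in\C$. The solutions $y$ of \eqref{sph} of class $r^{\ell-1}$ on $(0,a_1]$ form a three-dimensional space $\mathcal R(\ell,\lambda)$. It has bases, locally holomorphic in $(\ell,\lambda)$, whose exterior product is
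\begin{equation}\label{wedge}
\Omega(r)=r^{3\ell-1}\big(\mathbf v(\ell)+o(1)\big),\qquad r\to0,
\end{equation}
where $\mathbf v(\ell)\neq0$ is a polynomial in $\ell$ independent of $\lambda$.

Likewise, \eqref{tor} has a unique solution of class $r^\ell$ with $W\sim r^\ell$. The system \eqref{rad} has unique solutions $U_+\sim r$ and $U_-\sim r^{-2}$ of classes $r$ and $r^{-2}$. These solutions are holomorphic in the parameters.
\end{lemma}

We define the following functions.
\begin{itemize}
\item $\Delta^B(\ell,\lambda)=a_1^2T(a_1)$ and $\Delta^R_\pm(\lambda)=a^2R_\pm(a)$, for the solutions in the lemma.
\item $\Delta^M(L,\lambda)=a^3T(a)$, for the solution of \eqref{tor} in the mantle with $W(a_2)=a_2$ and $T(a_2)=0$. For a solid model, $\Delta^M=1$.
\item $\Delta^T(\ell,\lambda)=\Delta^B(\ell,\lambda)\,\Delta^M(L,\lambda)$.
\item $\Delta^S(\ell,\lambda)$ is the determinant of the spheroidal boundary conditions. For a solid model, we apply \eqref{bc} to a basis satisfying \eqref{wedge}. For a terrestrial model and $\lambda\ne0$, we add the four solutions in the fluid and the six solutions in the mantle with unit initial data at $a_1$ and $a_2$. We also add the five matching conditions at each of these two radii. The determinant then has order $13$.
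\end{itemize}
Note that $\Delta^S$ depends on the basis of $\mathcal R$ only through $\Omega$, and is linear in $\Omega$. For two functions of $\lambda$, we write
\[
f\doteq\tilde f\quad\text{if}\quad f(\lambda)=c\lambda^k\tilde f(\lambda)\ \text{ for some } c\ne0 \text{ and } k\in\Z .
\]

\begin{prop}[Interpolation]\label{prop:interp}
Let $X=T$ or $S$, and assume that $\Sigma^X_\ell=\tilde\Sigma^X_\ell$ for all $\ell\in\mathcal L$. Then $\Delta^X(\ell,\cdot)\doteq\tilde\Delta^X(\ell,\cdot)$ for every $\ell\in\Z$ such that neither function vanishes identically.
\end{prop}

Lemma~\ref{lem:frob} and Proposition~\ref{prop:interp} are proved in Appendix~\ref{app:A}. The next result is proved in Section~\ref{sec:dec}.

\begin{prop}[Decoupling]\label{prop:dec}
There are nonzero constants $c_\pm$ such that
\[
\Delta^S(0,\lambda)=c_+\Delta^R_+(\lambda)\,\Delta^T(-1,\lambda),\qquad
\Delta^S(-1,\lambda)=c_-\Delta^R_-(\lambda)\,\Delta^T(0,\lambda).
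\]
\end{prop}

The spectra therefore determine the pairs $\big(\Delta^B(\ell,\cdot),\Delta^B(-\ell-1,\cdot)\big)$ and $(\Delta^R_+,\Delta^R_-)$. In Section~\ref{sec:KS} we show that each pair determines a Krein string. In Sections~\ref{sec:solid} and~\ref{sec:earth} we turn these strings into differential equations for the coefficients. To fix the initial data we use the following consequence of Weyl's law. It is in the spirit of \cite{BL}, and is proved in Appendix~\ref{app:B}.

\begin{prop}[Weyl invariants]\label{prop:weyl}
The toroidal spectra of a solid region, for $\ell\in\mathcal L$, determine the distribution of $r/v_S$ on that region with respect to $dr/r$. The spectra $\Sigma^T_\ell$ and $\Sigma_\ell^S$, $\ell\in\mathcal L$, determine the function
\[
D(t)=\int_{\{r/v_P(r)>t\}}\frac{dr}r,\qquad t>0 .
\]
\end{prop}

\section{The Kneser--Sommerfeld formula}\label{sec:KS}

\subsection{Norming constants from the reflected order}

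Both \eqref{tor} and \eqref{rad} have the form
\begin{equation}\label{scalar}
u'=\alpha u+\frac zp,\qquad z'=(q-\lambda\rho r^2)u-\alpha z,\qquad 0<r\le b .
\end{equation}
In the toroidal case, with an integer $\ell\ge0$, we take
\[
(u,z)=(W,r^2T),\quad p=\mu r^2,\quad \alpha=1/r,\quad q=(L-2)\mu,\quad b=a_1,\quad d=\ell .
\]
In the radial case we take
\[
(u,z)=(U,r^2R),\quad p=\gamma r^2,\quad \alpha=-2\theta/r,\quad q=4\eta-4\rho gr,\quad b=a,\quad d=1 .
\]
Let $u_+\sim r^d$ and $u_-\sim r^{-d-1}$ be the solutions of Lemma~\ref{lem:frob}, and put $\Delta_\pm(\lambda)=z_\pm(b,\lambda)$. The Wronskian is constant in $r$. Letting $r\to0$, we find
\begin{equation}\label{wr}
u_+(b,\lambda)\Delta_-(\lambda)-u_-(b,\lambda)\Delta_+(\lambda)=c_0:=-(2d+1)\lim_{r\to0}\frac{p}{r^2}\neq0 .
\end{equation}

In terms of the travel time $\tau(r)=\int_0^r(\rho r^2/p)^{1/2}dr$, the function $f=(p\rho r^2)^{1/4}u$ solves
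\begin{equation}\label{liou}
-f_{\tau\tau}+\Big(q_0+\frac q{\rho r^2}\Big)f=\lambda f,
\end{equation}
with finitely many transmission conditions. Here $q_0$ depends only on $p,\rho,\alpha$, and the potential equals $d(d+1)\tau^{-2}+O(1)$.

We use the standard facts about such perturbed Bessel equations. The problem with $z(b)=0$ and $u=O(r^d)$ has simple eigenvalues $\lambda_1<\lambda_2<\cdots$. They are the zeros of $\Delta_+$, which is entire of order $\frac12$. The eigenfunctions $u_n$ form an orthonormal basis of $L^2(\rho r^2dr)$, and we can take $u_1>0$ on $(0,b]$. Finally,
\begin{equation}\label{asy}
\Delta_+(-s^2)\sim Cs^{-d}e^{s\tau(b)},\qquad s\to+\infty,\quad C>0,
\end{equation}
since each interface only multiplies the growing solution by a positive constant. By \eqref{wr}, $\Delta_+$ and $\Delta_-$ have no common zero. In particular, neither vanishes identically.

The classical Kneser--Sommerfeld formula is the eigenfunction expansion of the Green function of Bessel's equation. We need its analogue for \eqref{scalar} at the boundary, with the coefficients expressed through $\Delta_\pm$ alone.

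\begin{lemma}\label{lem:KS}
If $\lambda$ is not an eigenvalue, then
\begin{equation}\label{KS}
\frac{u_+(b,\lambda)}{\Delta_+(\lambda)}=\sum_{n\ge1}\frac{u_n(b)^2}{\lambda_n-\lambda},
\qquad\text{where}\quad u_n(b)^2=\frac{-c_0}{\Delta_+'(\lambda_n)\,\Delta_-(\lambda_n)} .
\end{equation}
Moreover, $\sum_n u_n(b)^2=+\infty$.
\end{lemma}

\begin{proof}
The problem is associated with the form $\mathfrak q(u,u)=\int_0^b\big(p(u'-\alpha u)^2+qu^2\big)dr$. For $\varphi$ in the form domain, integration by parts gives
\[
\mathfrak q(u_+,\varphi)-\lambda\langle u_+,\varphi\rangle=\Delta_+(\lambda)\,\varphi(b).
\]
The coefficient of $u_n$ in $u_+/\Delta_+$ is therefore $u_n(b)/(\lambda_n-\lambda)$. The expansion converges in the form norm, for which evaluation at $b$ is continuous. This proves the first identity. The second follows by taking residues and using \eqref{wr}. The last assertion holds because evaluation at $b$ is not continuous in $L^2$.
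\end{proof}

\subsection{The associated string}

We use the following case of Krein's uniqueness theorem \cite{KK,KW}.

\begin{thm}[Krein]
Let $M$ be bounded, continuous and strictly increasing on $[0,\infty)$, with $M(0)=0$. For $\sigma<0$, the equation $-\frac d{dM}\frac{d\varphi}{d\xi}=\sigma\varphi$ has a nonzero bounded solution, unique up to a factor. The function $\sigma\mapsto-\varphi(0)/\varphi'(0)$ determines $M$.
\end{thm}

Define $m:(0,b]\to(0,1]$ and a piecewise smooth function $K$ on $(0,1]$ by
\begin{equation}\label{mK}
m(r)=\int_0^r\rho r^2u_1^2\,dr,\qquad K(m(r))=\frac1{p\,\rho r^2u_1^4} .
\end{equation}
Then
\begin{equation}\label{tau}
\tau(r)=\int_0^{m(r)}\sqrt{K(m)}\,dm .
\end{equation}

\begin{prop}\label{prop:string}
Consider two problems \eqref{scalar} with the same $d\ge1$. If $\Delta_+\doteq\tilde\Delta_+$ and $\Delta_-\doteq\tilde\Delta_-$, then $\lambda_1=\tilde\lambda_1$ and $K=\tilde K$.
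\end{prop}

\begin{proof}
By \eqref{asy}, the power of $\lambda$ relating $\Delta_+$ and $\tilde\Delta_+$ is zero. Hence $\lambda_n=\tilde\lambda_n$ for all $n$. If $\Delta_-=c\lambda^k\tilde\Delta_-$, then \eqref{KS} gives $\tilde u_n(\tilde b)^2=C\lambda_n^ku_n(b)^2$ whenever $\lambda_n\ne0$. For both problems, $\sum u_n(b)^2$ diverges and $\sum u_n(b)^2/(1+|\lambda_n|)$ converges. This forces $k=0$. Consequently, by \eqref{KS}, the function
\[
\Gamma(\lambda)=\frac{u_+(b,\lambda)}{u_1(b)^2\,\Delta_+(\lambda)}
\]
is the same for both problems.

Put $\xi=\int_r^b(pu_1^2)^{-1}dr$, which runs over $[0,\infty)$, and $M=1-m$. The function $\varphi=u_+/u_1$ is bounded, and \eqref{scalar} gives
\[
\frac{d\varphi}{d\xi}=z_1u_+-u_1z_+,\qquad -\frac d{dM}\frac{d\varphi}{d\xi}=(\lambda-\lambda_1)\varphi .
\]
Since $z_1(b)=0$, we have $-\varphi(0)/\varphi'(0)=\Gamma(\lambda)$. By Krein's theorem, $m$ is the same function of $\xi$ for both problems. Finally, $K=-d\xi/dm$.
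\end{proof}

\section{From the spheroidal system to scalar equations}\label{sec:dec}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
For $L=0$, the system \eqref{sph} is triangular in the following sense:
\begin{enumerate}
\item $r^2Q$ is constant;
\item if $Q=0$, then $(U,R)$ solves \eqref{rad};
\item if moreover $U=R=0$, then $P$ is constant;
\item if moreover $P=0$, then $(V,S)$ solves \eqref{tor} with $L=0$ in each solid region.
\end{enumerate}
These four steps define a filtration of the space of solutions in each region.

Let $\ell=0$. The elements of $\mathcal R$ involve only odd powers of $r$. Hence $Q=0$, the solution at step~2 is a multiple of $U_+$, and the solution at step~4 is a multiple of the toroidal solution of order $-1$. As $\dim\mathcal R=3$, each of the steps 2, 3, 4 contributes exactly one dimension. There is thus an adapted basis $y_1,y_2,y_3$ with $U=U_+$, $P=1$ and $V\sim r^{-1}$, respectively. Its minor in the coordinates $(U,P/r,V)$ is equivalent to $r^{-1}=r^{3\ell-1}$.

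Let $\ell=-1$. Now only even powers occur. The solution at step~2 is a multiple of $U_-$, the constant at step~3 is zero, and the solution at step~4 is a multiple of the toroidal solution of order $0$. There is an adapted basis with $Q=r^{-2}$, $U=U_-$ and $V\sim1$, respectively. Its minor in the coordinates $(Q,U,V)$ is equivalent to $r^{-4}=r^{3\ell-1}$.

In both cases, comparison with \eqref{wedge} shows that $\Omega$ is a nonzero multiple of $y_1\wedge y_2\wedge y_3$, with a factor independent of $\lambda$. The bases with unit initial data in the other regions are also adapted to the filtration.

We sort the boundary and matching conditions into those on $Q$, on $(U,R)$, on $P$, and on $S$. The last condition in \eqref{bc} goes into the third group if $\ell=0$. It goes into the first if $\ell=-1$, when it reads $Q(a)=0$. The matrix defining $\Delta^S$ is then block triangular. The first and third diagonal blocks have nonzero constant determinants. Up to nonzero constants, the second has determinant $\Delta^R_+$ if $\ell=0$ and $\Delta^R_-$ if $\ell=-1$, and the fourth has determinant $\Delta^B(-\ell-1,\lambda)\Delta^M(0,\lambda)$.
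\end{proof}

\begin{coro}\label{cor:data}
Consider two models, both solid or both terrestrial. If $\Sigma^T_\ell=\tilde\Sigma^T_\ell$ for $\ell\in\mathcal L$, then for all $\ell\in\Z$,
\[
\Delta^B(\ell,\cdot)\doteq\tilde\Delta^B(\ell,\cdot),\qquad \Delta^M(L,\cdot)\doteq\tilde\Delta^M(L,\cdot).
\]
If also $\Sigma^S_\ell=\tilde\Sigma^S_\ell$ for $\ell\in\mathcal L$, then the two radial equations have the same $\lambda_1$ and the same function $K$.
\end{coro}

\begin{proof}
By Section~\ref{sec:KS}, the functions $\Delta^B(\ell,\cdot)$ and $\Delta^R_\pm$ do not vanish identically. Nor does $\Delta^M(L,\cdot)$, whose zeros are the eigenvalues of a regular Sturm--Liouville problem. So Proposition~\ref{prop:interp} applies to $\Delta^T$ for all $\ell\in\Z$, and to $\Delta^S$ for $\ell=0,-1$.

Let $\ell\ge0$. The factor $\Delta^M$ cancels in the quotient
\[
\frac{\Delta^T(-\ell-1,\cdot)}{\Delta^T(\ell,\cdot)}=\frac{\Delta^B(-\ell-1,\cdot)}{\Delta^B(\ell,\cdot)},
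\]
and the two functions on the right have no common zero. Hence $\Delta^B(\ell,\cdot)$ and $\tilde\Delta^B(\ell,\cdot)$ have the same zeros in $\C\setminus\{0\}$. Hadamard's theorem gives $\Delta^B(\ell,\cdot)\doteq\tilde\Delta^B(\ell,\cdot)$, and the other toroidal relations follow by division. Proposition~\ref{prop:dec} then gives $\Delta^R_\pm\doteq\tilde\Delta^R_\pm$, and we apply Proposition~\ref{prop:string}.
\end{proof}

\section{Uniqueness result in the solid case}\label{sec:solid}

We first recover the density and the rigidity from the two orders $\ell=1$ and $\ell=2$.

\begin{prop}\label{prop:ball}
Consider two models, both solid or both terrestrial, with $a_1=\tilde a_1$ and $\Sigma^T_\ell=\tilde\Sigma^T_\ell$ for $\ell\in\mathcal L$. Then $(\tilde\rho,\tilde\mu)=\beta(\rho,\mu)$ on $(0,a_1)$ for some constant $\beta>0$.
\end{prop}

\begin{proof}
For $\ell=1,2$, let $f_\ell$ be the normalized ground state of \eqref{liou}, with eigenvalue $\lambda_1^{(\ell)}$. By Corollary~\ref{cor:data}, Proposition~\ref{prop:string} and \eqref{tau}, the two models have the same $\lambda_1^{(\ell)}$, the same $\tau(a_1)$, and the same function $m$ of $\tau$. Since $f_\ell^2=dm/d\tau$, they have the same $f_\ell(\tau)$. Subtracting the equations \eqref{liou} for $\ell=1$ and $\ell=2$, we get, away from the interfaces,
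\[
\frac{4v_S^2}{r^2}=\frac{f_2''}{f_2}-\frac{f_1''}{f_1}+\lambda_1^{(2)}-\lambda_1^{(1)} .
\]
Thus $d\log r/d\tau=v_S/r$ is the same function of $\tau$ for both models. As $a_1=\tilde a_1$, it follows that $r(\tau)=\tilde r(\tau)$ and $v_S=\tilde v_S$. For $\ell=1$ the ground state is the rigid rotation $W=Cr$, so $f_1^2=C^2r^4\rho v_S$. Hence $\tilde\rho/\rho$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solid}]
The masses are equal, so $\beta=1$ in Proposition~\ref{prop:ball}. This proves the first assertion and gives $g=\tilde g$. Assume now that the spheroidal spectra agree as well. By Corollary~\ref{cor:data}, the radial equations have the same $\lambda_1$ and $K$. Let $(U,R)$ be the normalized radial ground state. By \eqref{mK},
\begin{equation}\label{closed}
m'=\rho r^2U^2,\qquad \frac1\gamma=K(m)\,\rho r^4U^4 .
\end{equation}
Substituting this expression for $1/\gamma$ in \eqref{rad}, with $\lambda=\lambda_1$, gives a closed system for $(m,U,R)$. The triple $(\tilde m,\tilde U,\tilde R)$ solves the same system. We show that the two solutions coincide.

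\medskip\noindent\textbf{Step 1: the value at the centre.}
For small $t$, the set $\{r/v_P>t\}$ is an interval $(r(t),a]$ with $r(t)\sim v_P(0)\,t$. Hence
\[
v_P(0)=\lim_{t\to0}\frac{a\,e^{-D(t)}}t ,
\]
and Proposition~\ref{prop:weyl} gives $\gamma(0)=\tilde\gamma(0)$.

\medskip\noindent\textbf{Step 2: the singular point.}
Near $r=0$, put
\[
e=\frac{m^{1/5}}r,\qquad u=\frac Ur,\qquad \Theta=R+4\mu u=\gamma(3u+ru').
\]
These functions are smooth, even and positive, because $U\hat r$ is a smooth vector field by elliptic regularity. By \eqref{closed}, the function $K_0(t)=t^8K(t^5)$ satisfies $K_0(re)=e^8/(\gamma\rho u^4)$. It is therefore smooth and even near $0$. The system becomes
\begin{equation}\label{centre}
\begin{aligned}
r(\log e)'&=\frac{\rho u^2}{5e^5}-1,\\
r(\log u)'&=\frac{K_0(re)\,\rho\,\Theta u^3}{e^8}-3,\\
r(\log\Theta)'&=(4r\mu'-4\rho gr-\lambda_1\rho r^2)\,\frac u\Theta .
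\end{aligned}
\end{equation}
At $r=0$ we have
\[
e^2=\frac\rho{25K_0\gamma},\qquad u^2=\frac{5e^5}\rho,\qquad \Theta=3\gamma u .
\]
By Step~1, the vector $X=(\log e,\log u,\log\Theta)$ satisfies $X(0)=\tilde X(0)$. The Jacobian matrix of the right-hand side of \eqref{centre} at this point is
\[
J=\begin{pmatrix}-5&2&0\\-24&9&3\\0&0&0\end{pmatrix},
\]
with eigenvalues $0$, $1$ and $3$.

The difference $E=X-\tilde X$ is smooth and even, vanishes at $0$, and satisfies $rE'=(J+O(r^2))E$. Since $2$ is not an eigenvalue of $J$, the coefficient of $r^2$ in $E$ is zero. Thus $E=O(r^4)$. In a basis diagonalizing $J$, Gronwall's lemma gives $|E(r)|\le C(r/\varepsilon)^3|E(\varepsilon)|$ for $0<\varepsilon<r$ small. Letting $\varepsilon\to0$, we find $E=0$ near the centre.

\medskip\noindent\textbf{Step 3: continuation.}
The functions $m,U,R$ are continuous. Suppose that the two solutions agree on $(0,r_0]$, with $r_0<a$. Both $m$ and $\tilde m$ are strictly increasing. So, just to the right of $r_0$, they take values in a common interval on which $K$ is smooth up to the endpoints. The functions $\rho,\mu,g$ are smooth just to the right of $r_0$ too. By the Cauchy--Lipschitz theorem, the solutions agree beyond $r_0$. They therefore agree on $(0,a]$, and \eqref{closed} gives $\gamma=\tilde\gamma$. Hence $\kappa=\tilde\kappa$.
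\end{proof}

\section{Uniqueness result in the terrestrial case}\label{sec:earth}

\subsection{A Green identity in the mantle}

The function $\Delta^M$ is invariant under $\ell\mapsto-\ell-1$, so the reflection gives no norming constants in the mantle. We use instead an orthogonality relation for products of solutions, a nonlinear analogue of the Green identity in \cite[Section~3.1]{GGHN}.

\begin{prop}\label{prop:shell}
Consider two terrestrial models with the same radius and $\Sigma^T_\ell=\tilde\Sigma^T_\ell$ for $\ell\in\mathcal L$. Then $a_2=\tilde a_2$, and $(\tilde\rho,\tilde\mu)=\beta(\rho,\mu)$ in the mantle for some constant $\beta>0$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:data}, the two mantles have the same toroidal spectra. By Proposition~\ref{prop:weyl}, the functions $n=r/v_S$ and $\tilde n$ have the same distribution. Its total mass is $\log(a/a_2)$, so $a_2=\tilde a_2$. Both functions are increasing, so $n=\tilde n$.

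Put $x=\log r\in[x_0,x_*]$ and $A=\mu r^3$. We write $\lambda=-s^2$ and $L-2=ts^2$, and set $\zeta=(t+n^2)^{1/2}$ and $Z=A\zeta$. In this proof a prime denotes $d/dx$. Equation \eqref{SL} reads
\[
(Aw')'=s^2\zeta^2Aw ,
\]
and $\Delta^M=(Aw')(x_*)$ for the solution $w$ with $w(x_0)=1$ and $w'(x_0)=0$. The WKB approximation in each layer gives, as $s\to+\infty$,
\begin{equation}\label{wkb}
\Delta^M\sim\frac s2\sqrt{Z(x_0)Z(x_*)}\;e^{s\int\zeta\,dx}\prod_j\frac{Z_j^++Z_j^-}{2(Z_j^+Z_j^-)^{1/2}},
\end{equation}
locally uniformly in $t>-n(x_0)^2$. The product is over the interfaces, and $\pm$ denote one-sided limits.

\medskip\noindent\textbf{Step 1: the jumps.}
For a fixed integer $\ell$, \eqref{wkb} gives $\Delta^M\sim Cse^{s\int n\,dx}$, with $C$ independent of $\ell$. The relation $\Delta^M\doteq\tilde\Delta^M$ therefore reads $\tilde\Delta^M=c\,\Delta^M$, with $c$ independent of $\ell$. By Lemmas~\ref{lem:growth} and~\ref{lem:blaschke} and analytic continuation, this holds for all $(L,\lambda)\in\C^2$.

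Let $x_1<\dots<x_k$ be the jumps of $n$. By (H1), $A$ and $\tilde A$ are continuous elsewhere. Hence, by \eqref{wkb}, the product
\[
\prod_{j=1}^k\frac{\tilde A_j^+\zeta_j^++\tilde A_j^-\zeta_j^-}{A_j^+\zeta_j^++A_j^-\zeta_j^-}
\]
does not depend on $t$. The factors with $j>1$ are holomorphic and nonzero at $t=-(n_1^-)^2$. The first factor has a branch point there unless $\tilde A_1^+/\tilde A_1^-=A_1^+/A_1^-$, in which case it is constant. By induction, these ratios agree for all $j$. Thus $h=(\tilde A/A)^{1/2}$ is continuous, and \eqref{wkb} gives $c=h(x_0)h(x_*)$.

\medskip\noindent\textbf{Step 2: the Green identity.}
Extend $Ah'$ by zero outside $[x_0,x_*]$, and define the finite measure $\nu=h^{-1}(Ah')'$. Let $\tilde w_*$ be the solution for the second model with $\tilde w_*(x_*)=1$ and $\tilde w_*'(x_*)=0$. Then $(\tilde A\tilde w_*')(x_0)=-\tilde\Delta^M$. The function $\psi=h\tilde w_*$ satisfies
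\[
(A\psi')'=s^2\zeta^2A\psi+\psi\,\nu
\]
in the open interval. Green's formula, with the atoms of $\nu$ at the endpoints included, gives
\[
\int_{[x_0,x_*]}w\psi\,d\nu=\frac{\tilde\Delta^M}{h(x_0)}-h(x_*)\Delta^M=0 .
\]
By the WKB approximation, $s\,w\psi/(h(x_*)\Delta^M)$ converges pointwise and boundedly to $1/(Z^++Z^-)$, where $Z=0$ outside $[x_0,x_*]$. Therefore
\begin{equation}\label{abel}
\int_{[x_0,x_*]}\frac{d\nu}{A^+\zeta^++A^-\zeta^-}=0
\end{equation}
for $t>0$, and by analyticity for all $t\notin(-\infty,-n(x_0)^2]$.

\medskip\noindent\textbf{Step 3: Abel inversion.}
The contribution of $[x_1,x_*]$ to \eqref{abel} is holomorphic off $(-\infty,-(n_1^-)^2]$. So the contribution of $[x_0,x_1)$ has no jump across the remaining part of the cut. This means that
\[
\int_{\{n^2<\sigma\}}\frac{d\nu}{(A^++A^-)(\sigma-n^2)^{1/2}}=0\qquad\text{for almost all }\sigma<(n_1^-)^2 .
\]
The Abel transform is injective and $n$ is strictly increasing, so $\nu=0$ on $[x_0,x_1)$. An atom at $x_1$ would now be the only term of \eqref{abel} with a branch point at $-(n_1^-)^2$. Hence $\nu(\{x_1\})=0$. Repeating the argument on the following intervals, we get $\nu=0$. On the last interval, which is the only one if $k=0$, the Abel equation holds for almost every $\sigma$ and so covers the atom at $x_*$. It follows that $Ah'=0$, and $h$ is constant.
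\end{proof}

\subsection{Proof of Theorem~\ref{thm:earth}}

By Corollary~\ref{cor:data}, the radial equations have the same $\lambda_1$ and $K$. Let $(U,R)$ again be the normalized radial ground state. By \eqref{tau}, we have $\int_r^adr/v_P=\int_{m(r)}^1\sqrt K\,dm$. Together with \eqref{closed}, this shows that
\begin{equation}\label{same}
v_P=\tilde v_P\ \text{ on }(r_0,a)\quad\Longrightarrow\quad m=\tilde m\ \text{ and }\ \rho U^2=\tilde\rho\,\tilde U^2\ \text{ on }(r_0,a).
\end{equation}
We proceed from the surface to the centre.

\medskip\noindent\textbf{Step 1: the top of the mantle.}
Let $t_*$ be the larger of the suprema of $r/v_P$ and $r/\tilde v_P$ over the core. Exchanging the models if necessary, we have $t_*<a/v_P(a)$ by (H2). For $t>t_*$, (H1) shows that $\{r/v_P>t\}$ and $\{r/\tilde v_P>t\}$ are intervals ending at $a$, or are empty. They have the same measure $D(t)$. Hence $v_P=\tilde v_P$ on some interval $(r_0,a)$.

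By Proposition~\ref{prop:shell}, $(\tilde\rho,\tilde\mu,\tilde\gamma)=\beta(\rho,\mu,\gamma)$ on this interval. By \eqref{same}, $\tilde U=\beta^{-1/2}U$. The first equation of \eqref{rad} gives $\tilde R=\beta^{1/2}R$, and the second then gives $\tilde g=g$. Since $(r^2g)'=4\pi G\rho r^2$ and $G>0$, we obtain $\beta=1$.

\medskip\noindent\textbf{Step 2: the mantle.}
The two models now have the same $\rho,\mu,g$ throughout the mantle, and the same $(m,U,R)$ near $a$. Step~3 of the proof of Theorem~\ref{thm:solid}, run downwards, shows that $(m,U,R)$ and $\gamma$ agree on $(a_2,a)$.

\medskip\noindent\textbf{Step 3: the outer core.}
We subtract the contribution of the mantle from $D$. The increasing functions $r/v_P$ and $r/\tilde v_P$ then have the same distribution on $(0,a_2)$, so they are equal. By (H2), $a_1=\tilde a_1$. By \eqref{same}, $m=\tilde m$ on $(0,a)$. In the fluid,
\[
\mu=0,\qquad \rho=\frac{m'}{r^2U^2},\qquad \gamma=\rho v_P^2 .
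\]
With these substitutions, \eqref{rad} and $(r^2g)'=4\pi G\rho r^2$ form a closed system for $(U,R,g)$. The system and the data at $a_2$ are the same for both models, and $U>0$. By the Cauchy--Lipschitz theorem, the solutions agree on $[a_1,a_2]$. So do $\rho$ and $\kappa$ in the fluid.

\medskip\noindent\textbf{Step 4: the inner core.}
By Proposition~\ref{prop:ball}, $(\tilde\rho,\tilde\mu)=\beta'(\rho,\mu)$ on $(0,a_1)$. By \eqref{same}, $U^2=\beta'\tilde U^2$ there. Since $U(a_1)=\tilde U(a_1)>0$, we get $\beta'=1$. Finally, $v_P=\tilde v_P$ gives $\kappa=\tilde\kappa$. \qed

\section{Conclusion}

For solid planets, the labelled frequencies, the radius and the mass determine the three coefficients without any geometric assumption. For planets with a fluid core, our result is restricted to the class defined by (H1) and (H2), and does not cover an ocean. It also uses the toroidal modes of the inner core, which belong to the spectrum but are not seen at the surface.

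The restriction to (H1) and (H2) arises because the fluid separates the toroidal modes of the mantle from the centre, where the orders $\ell$ and $-\ell-1$ differ. We do not know whether these conditions can be removed, or whether finitely many angular orders suffice.

\appendix

\section{Proofs of Lemma~\ref{lem:frob} and Proposition~\ref{prop:interp}}\label{app:A}

\begin{proof}[Proof of Lemma~\ref{lem:frob}]
Near the centre, \eqref{sph} reads $ry'=\mathcal B(r)y$. The matrix $\mathcal B$ is smooth and even in $r$, and affine in $(L,\lambda)$. The matrix $\mathcal B_0=\mathcal B(0)$ is independent of $\lambda$ and block triangular. Its diagonal blocks correspond to the static Lam\'e system with constant coefficients and to Laplace's equation. Its eigenvalues therefore form the two groups
\[
\{\ell-1,\ \ell-1,\ \ell+1\}\qquad\text{and}\qquad\{-\ell-2,\ -\ell-2,\ -\ell\}.
\]
For $\ell\in\mathcal D$, no eigenvalue of the first group differs from one of the second by an even integer. Let $\Pi(\ell)$ be the spectral projection for the first group. It is rational in $\ell$, so the line $\bigwedge^3\operatorname{Ran}\Pi$ has a polynomial generator $\mathbf v(\ell)$ without zeros.

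Fix a large $N$. There is a matrix $\mathcal T(r)$, polynomial in $r^2$ with $\mathcal T(0)=I$, such that $y=\mathcal T\hat y$ transforms the system into
\[
r\hat y'=\big(\hat{\mathcal B}(r)+O(r^{2N})\big)\hat y ,
\]
where $\hat{\mathcal B}$ is a polynomial in $r^2$ commuting with $\Pi$, and $\hat{\mathcal B}(0)=\mathcal B_0$. Indeed, at order $r^{2j}$ one has to invert $\mathcal T_j\mapsto[\mathcal B_0,\mathcal T_j]-2j\mathcal T_j$ on the off-diagonal blocks, which is possible for $\ell\in\mathcal D$. All coefficients are holomorphic in $(\ell,\lambda)$.

The solutions of $r\hat y'=\hat{\mathcal B}\hat y$ with values in $\operatorname{Ran}\Pi$ are of class $r^{\ell-1}$. Those with values in $\ker\Pi$ are of class $r^{-\ell-2}$. For each of them, $\mathcal T\hat y$ solves the original system up to an error $O(r^{2N-C})$, with $C$ independent of $N$. For $N$ large, a Volterra equation from $r=0$ corrects it to an exact solution, with a correction of the same order that is holomorphic in the parameters. We obtain a basis of six solutions.

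The powers in the two classes are distinct. Hence the span of the first three solutions is independent of $N$ and equals $\mathcal R$. By Liouville's formula, their exterior product is $c\,r^{3\ell-1}(\mathbf v+o(1))$, with $c\ne0$ holomorphic. We divide one of them by $c$. The same proof applies to \eqref{tor}, with the groups $\{\ell\}$ and $\{-\ell-1\}$, and to \eqref{rad}, with the groups $\{1\}$ and $\{-2\}$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $\Delta$ be one of $\Delta^S$, $\Delta^T$, $\Delta^M$, regarded as a function of $(\ell,\lambda)$.
\begin{itemize}
\item[(i)] For a fixed integer $\ell\ge2$, we have $\log|\Delta|\le C(|\lambda|^{1/2}+|\lambda|^{-1/2})$ on $\C\setminus\{0\}$.
\item[(ii)] There is $\lambda_0>0$ such that, for each fixed real $\lambda>\lambda_0$, the function $\Delta$ extends holomorphically to $\operatorname{Re}\ell\ge2$ and satisfies there
\begin{equation}\label{nev}
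\log|\Delta|\le C\big(\operatorname{Re}\ell+|\ell|^{3/4}\big).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We treat $\Delta^S$. The toroidal case is the same, with one solution in place of three.

\emph{Near the centre.} The vector $\Omega$ solves the system $r\Omega'=\mathcal B^\wedge\Omega$ induced on $\bigwedge^3\C^6$, a space of dimension $20$. For $\operatorname{Re}\ell\ge2$, the eigenvalue $3\ell-1$ of $\mathcal B_0^\wedge$ is simple and has strictly the largest real part. With $\mathcal N=\mathcal B_0^\wedge-(3\ell-1)I$, triangularization gives $\|e^{x\mathcal N}\|\le C(1+|\ell|^2x)^{19}$ for $x\ge0$. It follows that $\omega=r^{1-3\ell}\Omega$ is the solution of
\[
\omega(r)=\mathbf v+\int_0^r(r/t)^{\mathcal N}\big(\mathcal B^\wedge(t)-\mathcal B_0^\wedge\big)\,\omega(t)\,\frac{dt}t .
\]
This equation defines $\Omega$ holomorphically in the whole half-plane, including the half-integers. Since $\|\mathcal B(t)-\mathcal B_0\|\le C(|\ell|^2+|\lambda|)t^2$, we have $|\omega(r)|\le2|\mathbf v|$ for $r\le r_*$. Here $r_*=c(1+|\lambda|)^{-1/2}$ in case (i), and $r_*=c|\ell|^{-20}$ in case (ii).

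It remains to bound the propagators on $[r_*,a]$. The changes of unknowns below cost only powers of $|\ell|$ and $|\lambda|^{\pm1}$. In the fluid we use the unknowns $(U,V,P,Q)$, with $R$ given by \eqref{fluid}. Differentiating \eqref{fluid} and using the equation for $R'$, we find
\begin{equation}\label{fl2}
(rV)'=U+\varpi\Big(\frac{gU+P}\lambda-rV\Big),\qquad \varpi=\frac{\rho'}\rho+\frac{\rho g}\kappa .
\end{equation}

\emph{Proof of (i).} Put $s=(1+|\lambda|)^{1/2}$. In a solid layer, the system for $(U,V,P/r,R/s,S/s,Q)$ has coefficients $O(s)$ for $r\ge r_*$. In a fluid layer, the system for $(U,|\lambda|^{1/2}V,P,Q)$ has coefficients $O(|\lambda|^{1/2}+|\lambda|^{-1/2})$. We conclude by Gronwall's lemma.

\emph{Proof of (ii).} Let $x=\log r$. In a solid layer, the vector
\[
\mathbf y=(U,\ rS,\ \ell V,\ rR/\ell,\ P/r,\ Q/\ell)
\]
satisfies $d\mathbf y/dx=(\ell\mathcal A(x)+O(1))\mathbf y$, uniformly down to $r=0$, where
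\[
\mathcal A=\begin{pmatrix}0&\mathcal A_1\\ \mathcal A_2&0\end{pmatrix}\oplus\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\mathcal A_1=\begin{pmatrix}\theta&1/\gamma\\ \eta+\mu&-\theta\end{pmatrix},\quad
\mathcal A_2=\begin{pmatrix}-1&1/\mu\\0&1\end{pmatrix}.
\]
The product $\mathcal A_1\mathcal A_2$ has trace $2$ and determinant $1$. Hence $(\mathcal A^2-I)^2=0$, and
\begin{equation}\label{frozen}
\|e^{t\ell\mathcal A(x)}\|\le C(1+t|\ell|)\,e^{t\operatorname{Re}\ell},\qquad t\ge0 .
\end{equation}
The matrix $\mathcal A$ is uniformly Lipschitz in each layer. We freeze it on intervals of length $t\le|\ell|^{-2/3}$, which leaves an error $O(|\ell|^{1/3})$ in the equation. By \eqref{frozen} and Gronwall's lemma, the propagator over such an interval has norm at most $C|\ell|^{1/3}e^{t\operatorname{Re}\ell}$. We need $O(|\ell|^{2/3}\log|\ell|)$ intervals. So the propagator from $r_*$ to $a_1$ is bounded by
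\[
(a_1/r_*)^{\operatorname{Re}\ell}\,e^{C|\ell|^{3/4}} .
\]
Its third exterior power is bounded by the cube of this quantity. The factor $r_*^{-3\operatorname{Re}\ell}$ is cancelled by the bound on $\Omega(r_*)$. Thus $\Omega(a_1)$ satisfies \eqref{nev}, and so does the propagator across the mantle.

In a fluid layer we take $\mathbf y=(U,\ell V,P/r,Q/\ell)$. By \eqref{fl2}, the matrix $\mathcal A$ is now block triangular, with diagonal blocks
\[
\begin{pmatrix}0&1\\1+\varpi g/\lambda&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
For $\lambda>\lambda_0:=1+2\sup|\varpi g|$, each block has two real, uniformly separated eigenvalues. By Duhamel's formula, \eqref{frozen} holds with $e^{Ct\operatorname{Re}\ell}$ in place of $e^{t\operatorname{Re}\ell}$. This suffices, since the fluid has finite length in $x$.
\end{proof}

\begin{lemma}\label{lem:blaschke}
A holomorphic function on $\operatorname{Re}\ell\ge2$ that satisfies \eqref{nev} and vanishes on $\mathcal L$ is identically zero.
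\end{lemma}

\begin{proof}
We have $\operatorname{Re}\ell^{3/4}\ge\cos(3\pi/8)\,|\ell|^{3/4}$. So the function becomes bounded after multiplication by $e^{-C'(\ell+\ell^{3/4})}$, for $C'$ large. By \eqref{muntz}, its zeros violate the Blaschke condition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interp}]
We omit the superscript $X$. Let $\ell\in\mathcal L$. The solutions selected in Lemma~\ref{lem:frob} are then those of finite energy. Hence the zeros of $\Delta(\ell,\cdot)$ in $\C\setminus\{0\}$ are the points of $\Sigma_\ell$.

The order of such a zero $\lambda_*$ equals its multiplicity as an eigenvalue. Otherwise, the matrix $\mathcal M(\lambda)$ of the boundary conditions would have a Jordan chain:
\[
\mathcal M(\lambda_*)\mathbf c_0=0,\qquad \mathcal M(\lambda_*)\mathbf c_1+\mathcal M'(\lambda_*)\mathbf c_0=0,\qquad \mathbf c_0\ne0 .
\]
Consider the solution with coefficients $\mathbf c_0+(\lambda-\lambda_*)\mathbf c_1$. Its value and its $\lambda$-derivative at $\lambda_*$ satisfy all the boundary conditions. They give displacements $\mathbf X_0\ne0$ and $\mathbf X_1$ with $(H-\lambda_*)\mathbf X_0=0$ and $(H-\lambda_*)\mathbf X_1=\mathbf X_0$, where $H$ is the self-adjoint operator of the problem. This is impossible.

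By the Weierstrass and Laurent decompositions, $\Delta(\ell,\lambda)=\lambda^kf_1(\lambda)f_2(1/\lambda)$, with $f_1,f_2$ entire and nonzero at $0$. By Lemma~\ref{lem:growth}(i), both have order at most $\frac12$. Hadamard's theorem now gives $\Delta(\ell,\cdot)\doteq\tilde\Delta(\ell,\cdot)$ for $\ell\in\mathcal L$.

Fix real numbers $\lambda,\lambda'>\max(\lambda_0,\tilde\lambda_0)$ and $t\ge1$. The function
\[
\begin{aligned}
\ell\longmapsto{}&\Delta(\ell,\lambda)\,\Delta(\ell,t\lambda')\,\tilde\Delta(\ell,t\lambda)\,\tilde\Delta(\ell,\lambda')\\
&-\tilde\Delta(\ell,\lambda)\,\tilde\Delta(\ell,t\lambda')\,\Delta(\ell,t\lambda)\,\Delta(\ell,\lambda')
\end{aligned}
\]
vanishes on $\mathcal L$. By Lemmas~\ref{lem:growth}(ii) and~\ref{lem:blaschke}, it vanishes for $\operatorname{Re}\ell\ge2$, and therefore on $\mathcal D$.

Let $\ell\in\Z$ be as in the statement, and put $\phi=\Delta(\ell,\cdot)/\tilde\Delta(\ell,\cdot)$. We have shown that $\phi(t\lambda)/\phi(\lambda)$ does not depend on $\lambda$. Differentiating at $t=1$, we see that $\lambda\phi'/\phi$ is constant. As $\phi$ is meromorphic and single-valued on $\C\setminus\{0\}$, it equals $c\lambda^k$ with $k\in\Z$.
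\end{proof}

\section{Proof of Proposition~\ref{prop:weyl}}\label{app:B}

For a speed $v$ defined on a union of layers, put
\[
I_v(t)=\frac1\pi\int\Big(t^2-\frac{v^2}{r^2}\Big)_+^{1/2}\,\frac{dr}v .
\]
For $0<t_1<t_2$, let $N_\ell$ be the number of eigenvalues in $(t_1^2\ell^2,t_2^2\ell^2)$. We claim that
\begin{equation}\label{weyl}
\lim_{\ell\to\infty}\frac{N_\ell}\ell=I(t_2)-I(t_1).
\end{equation}
For the toroidal modes of a solid region, $I=I_{v_S}$, taken over that region. For the spheroidal modes, $I=I_{v_P}+I_{v_S}$, taken over the whole planet and over its solid part, respectively.

The claim implies the proposition. Indeed, $I$ vanishes for small $t$, so \eqref{weyl} determines $I$. Subtracting the toroidal function from the spheroidal one gives $I_{v_P}$. By Abel inversion in $t^2$, the function $I_v$ determines the image of the measure $dr/v=(r/v)\,dr/r$ under $r\mapsto v^2/r^2$. It therefore determines the distribution of $r/v$ with respect to $dr/r$.

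We prove \eqref{weyl} for the spheroidal modes; the toroidal case is the scalar version of the same argument. The squared norm is $\int\rho(U^2+LV^2)r^2dr$. The energy \cite[Chapter~8]{DT} is the sum of the elastic form
\[
\int_0^a\Big[\kappa(U'+F)^2+\frac\mu3(2U'-F)^2+L\mu\Big(V'+\frac{U-V}r\Big)^2+\frac{L(L-2)\mu V^2}{r^2}\Big]r^2dr
\]
and the gravitational form
\[
\int_0^a\Big[4\pi G\rho^2U^2-2\rho gUF+\rho\Big(UP'+\frac{LVP}r\Big)\Big]r^2dr ,
\]
where $PY$ is the potential generated by the displacement $\mathbf X$. We have $g=O(r)$ and $\|\nabla(PY)\|_{L^2}\le4\pi G\|\rho\mathbf X\|_{L^2}$. So the gravitational form is bounded, with norm $O(\ell)=o(\ell^2)$. Since $I$ is continuous, we may drop it.

Next we cut $[0,a]$ into a small ball $[0,\delta]$ and finitely many thin shells, each contained in one layer. At the cuts we impose $U=0$, and also $V=0$ on the solid sides. This changes the resolvent by an operator of rank bounded independently of $\ell$. It therefore changes $N_\ell$ by $O(1)$. There are three kinds of pieces.

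\emph{The ball.} The Cartesian components of $\mathbf X$ involve only spherical harmonics of degree at least $\ell-1$. By Korn's first inequality, the elastic form is at least $c\|\nabla\mathbf X\|^2\ge c\,\ell(\ell-1)\delta^{-2}\|\mathbf X\|^2$. For small $\delta$, the ball contributes nothing to either side of \eqref{weyl}.

\emph{A solid shell of thickness $\varepsilon$.} Put $k=\sqrt L/r$ and $\hat V=\sqrt L\,V$. The principal part of the integrand is
\[
\gamma U'^2-2(\gamma-2\mu)kU'\hat V+\gamma k^2\hat V^2+\mu(\hat V'+kU)^2 .
\]
With frozen coefficients, its symbol has the eigenvalues $\gamma(\xi^2+k^2)$ and $\mu(\xi^2+k^2)$. It is thus coercive on $H_0^1$, uniformly in $\ell$. Freezing the coefficients and dropping the lower-order terms changes the eigenvalues by a factor $1+O(\varepsilon+1/\ell)$. Passing to periodic conditions changes the count by $O(1)$. The periodic eigenvalues are $v_P^2(\xi^2+k^2)$ and $v_S^2(\xi^2+k^2)$, with $\xi\in2\pi\Z/\varepsilon$.

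\emph{A fluid shell.} The form is $\int\kappa|\operatorname{div}\mathbf X|^2dx$. An operator $\mathcal C^*\mathcal C$ has the same nonzero spectrum as $\mathcal C\mathcal C^*$. So the nonzero spectrum is that of the scalar Neumann problem for $-\kappa\operatorname{div}(\rho^{-1}\nabla)$ in degree $\ell$. The previous argument applies to it and gives the single branch $v_P^2(\xi^2+k^2)$.

After division by $\ell$, the counts converge, up to an error that vanishes with $\varepsilon$, to a Riemann sum for $I(t_2)-I(t_1)$. Letting $\varepsilon\to0$ proves \eqref{weyl}. \qed

\end{document}
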